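\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\remark}{\medskip\noindent\textbf{Remark. }}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\dist}{dist}

\title{Local statistics of convex random surfaces and Whittaker processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real valued gradient surfaces on $\Z^d$, $d\ge2$, with a convex potential whose second derivative may tend to zero or to infinity exponentially fast. Our main result is that if the boundary data on a cube of radius $r$ lie within $o(r)$ of a plane of slope $u$, then the gradients at the center converge in law to a Gibbs measure $\mu_u$ that depends only on $u$. No spatial average is taken and no regularity of the data is assumed. Consequently the local statistics converge wherever a limit shape is differentiable, and $\mu_u$ is the only Gibbs measure of slope $u$, translation invariant or not. For the exponential potential we identify the $\mu_u$ as the bulk limits of Whittaker processes and of the geometric RSK array of the log-gamma polymer.
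\end{abstract}

\section{Introduction}

A gradient surface is a random function $\phi$ on a subset of $\Z^d$ whose density, given its boundary values, is proportional to
\begin{equation}
\exp\Big(-\sum_e V(\nabla\phi(e))\Big),
\end{equation}
where $e$ runs over nearest neighbor edges. If $V$ is convex and the domain has diameter $N$, then one expects, and in many cases knows \cite{DGI,She}, that $\phi(Np)/N$ concentrates around a limit shape $h(p)$. The local statistics problem concerns the lattice scale. It asks for a proof that the gradients near a site $x\approx Np$ follow the ergodic Gibbs measure of slope $\nabla h(p)$, whatever the boundary data. For domino tilings this was conjectured by Cohn, Kenyon and Propp \cite{CKP}, and for lozenge tilings it was proved by Aggarwal \cite{Agg}.

For real valued surfaces the averaged form of the problem is well understood. Funaki and Spohn \cite{FS} classified the translation invariant ergodic Gibbs measures when $c\le V''\le C$. Sheffield \cite{She} extended the classification to general convex potentials and proved large deviation principles that include spatial averages of local observables. These results do not apply at a given site, because a limit taken there has no a priori reason to be translation invariant.

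To our knowledge, all results at a given site have required $c\le V''\le C$. Miller \cite{Mil} treated $d=2$ with boundary data within a power of $\log N$ of a plane. Armstrong and Dario \cite{AD} proved large scale $C^{1,\alpha}$ estimates in all dimensions, and proposed extending this theory to degenerate potentials. For such potentials there are fluctuation bounds at zero slope \cite{MP} and, under polynomial growth, a hydrodynamic limit \cite{Dar}.

A central example is $V(t)=e^t$. It is not even, it does not grow at $-\infty$, and its second derivative is bounded neither above nor away from zero. It is the interaction in Whittaker processes \cite{OC,BC,COSZ,OSZ}, which encode the partition functions of non-intersecting polymers. Johnston and O'Connell \cite{JO} studied these arrays as random interfaces and gave a conjectural description of their macroscopic shape. We know of no previous result on their bulk local limit.

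In the present work we solve the local statistics problem in every dimension $d\ge2$, for all potentials such that $V''$ is positive and changes by a bounded factor over unit distances. The proof has three steps.
\begin{enumerate}
\item Run the Langevin dynamics of the surface and of a reference Gibbs measure with the same noise, and prove that their difference is H\"older continuous on large scales.
\item Deduce that a surface which is flat on one scale is flatter on the next. This gives gradient bounds at every site.
\item Apply the first step to a local limit and its translate, to show that the limit is translation invariant.
\end{enumerate}
The coupling is that of \cite{FS}. H\"older regularity for the difference of two systems with degenerate coefficients was used to prove local universality of random matrices in \cite{EY,BEYY,LY}. The second step follows the compactness approach to regularity \cite{AL,Sav}, and a passage from macroscopic to local information through many scales also underlies \cite{Agg,AD}.

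The difficulty is that the coefficients in the equation for the difference depend on a surface about which nothing is known locally. Our main observation is that De Giorgi's method can be run with estimates that involve \emph{only the reference surface}. Two inputs control the reference surface. The first is a Peierls bound at every slope, which we derive from Pr\'ekopa's theorem; in \cite{MP} such bounds come from reflection positivity. The second is that no small set of sites stays decoupled from its neighbors for long. Averaging degenerate conductances in time is an idea of \cite{MO,BR}, applied to surfaces in \cite{Dar}.

The paper is organized as follows. Section \ref{sec:results} defines the model and states the results. Section \ref{sec:apriori} introduces the coupling and the a priori estimates. Section \ref{sec:holder} contains the H\"older estimate and Section \ref{sec:flat} the improvement of flatness. The main results are proved in Section \ref{sec:main}, and two a priori estimates are proved in Section \ref{sec:tails}.

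\section{Main results}\label{sec:results}

\subsection{Definition of model}

Fix $d\ge2$ and potentials $V_1,\dots,V_d\in C^2(\R)$. We assume that for some $\Lambda\ge1$,
\begin{equation}\label{ass}
0<V_i''(s)\le\Lambda V_i''(t)\qquad\text{whenever }|s-t|\le1 .
\end{equation}
Examples are $e^t$, $\cosh t$, $\log\cosh t$, $\sqrt{1+t^2}$, polynomials with $V''>0$, and all potentials with $c\le V''\le C$. For an edge $e=(x,x+\mathbf e_i)$ we put $V_e=V_i$ and $\nabla\phi(e)=\phi(x+\mathbf e_i)-\phi(x)$.

Let $Q_r(x)=\{y\in\Z^d:|y-x|_\infty\le r\}$, $Q_r=Q_r(0)$ and $\partial Q_r=\{|y|_\infty=r\}$. For $b:\partial Q_r\to\R$, let $\PP_r^b$ be the law of the function $\phi$ that equals $b$ on $\partial Q_r$ and has density proportional to $\exp(-\sum_{e\subset Q_r}V_e(\nabla\phi(e)))$ in the interior. We write $\ell_u(x)=u\cdot x$ and $\osc f=\max f-\min f$.

\begin{defn}
A random function, considered modulo constants, is \emph{Gibbs in a cube} if its conditional law inside the cube, given all other values, is the corresponding translate of $\PP_r^b$. A \emph{Gibbs measure} is the law of a function that is Gibbs in every cube. It has \emph{slope} $u\in\R^d$ if $r^{-1}\osc_{Q_r}(\phi-\ell_u)\to0$ in probability. Boundary data $b$ on $\partial Q_r$ are \emph{$(u,\delta)$-flat} if $\osc_{\partial Q_r}(b-\ell_u)\le\delta r$.
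\end{defn}

Convergence of laws always means weak convergence of each finite family of gradients.

\subsection{Gibbs measures and local statistics}

\begin{thm}\label{thm:gibbs}
For every $u\in\R^d$ there is exactly one Gibbs measure $\mu_u$ of slope $u$. It is translation invariant and tail trivial, and it depends continuously on $u$.
\end{thm}

Our main result is the following.

\begin{thm}\label{thm:local}
Let $K,\eps>0$ and let $O$ be a bounded continuous function of finitely many gradients. There are $\delta>0$ and $r_0$ such that, if $|u|\le K$, $r\ge r_0$ and $b$ is $(u,\delta)$-flat on $\partial Q_r$, then
\begin{equation}
\big|\E_r^b[O]-\mu_u(O)\big|\le\eps .
\end{equation}
\end{thm}

\begin{cor}\label{cor:shape}
Let $U\subset\R^d$ be open. Suppose that for each compact $U'\subset U$ and all large $N$, $\phi_N$ is Gibbs in every cube contained in $NU'$. Suppose also that $\phi_N(\lfloor Np\rfloor)/N$ converges to a continuous function $h(p)$, locally uniformly in probability. Then the set of points at which $h$ is differentiable is open, and $h$ is $C^1$ on it. If $p$ is such a point and $x_N/N\to p$, then $\phi_N(x_N+\cdot)$ converges in law to $\mu_{\nabla h(p)}$.
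\end{cor}

\remark If $h$ is locally Lipschitz, this open set has full measure by Rademacher's theorem.

\subsection{Whittaker processes}

Let $d=2$ and $V_1(t)=V_2(t)=e^t$. We consider two families of arrays.

\medskip\noindent
\textbf{(W1)} The Whittaker process with equal parameters and a prescribed top row \cite{OC,BC} is the array $(T_{k,i})_{1\le i\le k\le N}$ with density proportional to
\begin{equation}
\exp\Big(-\sum_{1\le i\le k<N}\big(e^{T_{k,i}-T_{k+1,i}}+e^{T_{k+1,i+1}-T_{k,i}}\big)\Big).
\end{equation}
The top row is arbitrary, subject to $|T_{N,i}|\le KN$. Put $\phi_N(i,i-k)=T_{k,i}$ and $U=\{p_1>0,\ p_2<0,\ p_1-p_2<1\}$.

\medskip\noindent
\textbf{(W2)} Fix $a,\theta>0$. Let $(\omega_{ij})$ be an $N\times\lfloor aN\rfloor$ matrix of independent weights such that $1/\omega_{ij}$ is Gamma distributed with shape $\theta$. The geometric RSK correspondence maps it to a positive array $(t_{ij})$, whose last entry is the partition function of the log-gamma polymer. By \cite[Section 3]{OSZ}, $\phi_N=-\log t$ has density proportional to
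\begin{equation}\label{w2}
\exp\Big(-\mathcal H+\theta\sum_{x\in D}\phi(x)\Big),\qquad \mathcal H:=e^{\phi(1,1)}+\sum_ee^{\nabla\phi(e)}=\sum_{i,j}\frac1{\omega_{ij}},
\end{equation}
where $D$ is the diagonal through the last entry. Let $U$ be $(0,1)\times(0,a)$ with the line $p_2-p_1=a-1$ removed.

\begin{thm}\label{thm:whit}
In both cases, every sequence $N\to\infty$ has a subsequence with the following property. There are an open set $U_0\subset U$ of full measure and a continuous function $u:U_0\to\R^2$ such that $\phi_N(x_N+\cdot)$ converges in law to $\mu_{u(p)}$ whenever $x_N/N\to p\in U_0$.
\end{thm}

\remark The function $u$ is the gradient of the limiting height profile. We pass to a subsequence because we do not prove that this profile is unique, which is part of the conjecture in \cite{JO}. The measures $\mu_u$ do not depend on the subsequence or on the array.

\section{Coupling and a priori estimates}\label{sec:apriori}

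\subsection{Conventions and notations}

The constants $C,c>0$ depend on $d$, on the potentials, and on the parameter $K$ when there is one. The radius $r$ is large, and we omit integer parts. From \eqref{ass}, each potential satisfies
\begin{equation}\label{secant}
\Lambda^{-1}V''(t)\min(|a|,1)\le|V'(t+a)-V'(t)|\le\Lambda^{1+|a|}V''(t)|a| .
\end{equation}
Taking $a=\mp1$ for $\pm t\ge1$ and using that $V'$ is increasing, we also get
\begin{equation}\label{growth}
V''(t)\le C(1+|V'(t)|),\qquad 1+|V'(s)|\le C(1+|V'(t)|)\quad\text{for }|s-t|\le1 .
\end{equation}
We put $X_e(\phi)=1+|\nabla\phi(e)|+|V_e'(\nabla\phi(e))|$.

We use two facts about log-concavity. Marginals of log-concave functions are log-concave \cite{Pre}. If a random vector $Y$ has a log-concave law and a seminorm satisfies $\PP(\|Y\|\le a)\ge2/3$, then $\PP(\|Y\|>ta)\le Ce^{-ct}$ for $t\ge1$; this is Borell's lemma \cite{Bor}.

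A \emph{finite surface} is specified by a finite connected oriented multigraph, a nonempty set $\mathcal B$ of vertices at which $\phi$ is prescribed, and an energy
\[
H(\phi)=\sum_eV_e(\nabla\phi(e))+\ell(\phi).
\]
Each $V_e$ is one of the $V_i$, $\ell$ is linear, and $\nabla\phi(e)$ may include a constant offset. We require that $e^{-H}$ be integrable in the free variables, and the law of $\phi$ is proportional to it. Then $H$ grows at least linearly in these variables. By convexity this remains true if we change the prescribed values or prescribe more of them. By \eqref{growth}, $|V'(t)|\le C(1+|t|+|V(t)|)$, so each $X_e$ has all moments. The measures $\PP^b_r$ and the arrays (W1), (W2) are finite surfaces. For (W2) one adds a prescribed vertex adjacent to $(1,1)$.

\subsection{Coupled Langevin dynamics}

The Langevin dynamics of a finite surface is
\begin{equation}\label{langevin}
d\phi_t(x)=-\partial_xH(\phi_t)\,dt+\sqrt2\,dB_t(x),\qquad x\notin\mathcal B .
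\end{equation}
Since $H$ is convex and coercive, it is well posed and preserves the law of the surface. Let $\psi_t,\phi_t$ be two solutions with the same Brownian motions but different prescribed values. We put
\[
w=\phi-\psi,\qquad F_e=V_e'(\nabla\phi(e))-V_e'(\nabla\psi(e)),\qquad A_e=V_e''(\nabla\psi(e)).
\]
Then $F_e$ has the sign of $\nabla w(e)$, and $\partial_tw=-\nabla^*F$ outside $\mathcal B$, where $\nabla^*$ is the adjoint of $\nabla$.

\begin{lem}\label{lem:coupling}
There is a unique law of a stationary pair $(\psi_t,\phi_t)$ whose marginals are the two surfaces. It satisfies $\min_{\mathcal B}w\le w\le\max_{\mathcal B}w$.
\end{lem}

\begin{proof}
Start the two solutions from their invariant laws and average the joint law over long times. The averages are tight and any limit is invariant. With $k=\max_{\mathcal B}w$,
\[
\frac d{dt}\,\frac12\sum_x(w-k)_+^2=-\sum_eF_e\nabla(w-k)_+(e).
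\]
Each term in the last sum is nonnegative, and the sum has mean zero by stationarity. Thus $(w-k)_+$ has zero gradient and vanishes. The lower bound is symmetric. For uniqueness, couple two stationary pairs in the same way and apply the bound to components with equal prescribed values.
\end{proof}

By uniqueness the coupling is measurable in the prescribed values, so these may be random.

Now suppose that the graph is $Q_r$. Let $\eta(t,x)$ be Lipschitz in $t$ with $|\nabla\eta|\le g$. Suppose that $f=(w-\eta)_+$ vanishes on the boundary of a cube $Q\subset Q_r$, and extend it by zero outside $Q$. Let $E(t)$ be the set of edges that meet $\{f>0\}$. We have $\nabla f=\chi(\nabla w-\nabla\eta)$ with $\chi(e)\in[0,1]$. Hence $F_e\nabla f(e)\ge0$ when $|\nabla w(e)|\ge g$. On the other edges \eqref{secant} gives $|F_e\nabla f(e)|\le2\Lambda^{1+g}g^2A_e$. Therefore
\begin{equation}\label{energy}
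\frac d{dt}\,\frac12\sum_xf^2+\sum_e|F_e||\nabla f(e)|\le Ce^{Cg}g^2\sum_{e\in E(t)}A_e+\sum_xf\,|\partial_t\eta| .
\end{equation}
The weights $A_e$ on the right depend only on $\psi$. If $Q=Q_r$ and $\eta$ does not depend on $t$, the first term has mean zero given the boundary data.

\subsection{Variance and tail bounds}

\begin{lem}\label{lem:var}
In a finite surface, let $e_1,\dots,e_m$ be a self-avoiding path from $x$ to $y$ with at most one vertex in $\mathcal B$. Then $\Var(\phi(y)-\phi(x))\le\sum_k\Var\nabla\phi(e_k)$.
\end{lem}

\begin{proof}
Merge $\mathcal B$ into a single vertex, using offsets. The law is then a measure on functions modulo constants, and we may normalize $\phi(x)=0$ instead. Reveal the values along the path one at a time. By Lemma \ref{lem:coupling}, the conditional mean of $\phi(y)$ is a $1$-Lipschitz function of the last value revealed. So the $k$th martingale increment has variance at most $\Var\nabla\phi(e_k)$.
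\end{proof}

The next lemma is proved in Section \ref{sec:tails}.

\begin{lem}\label{lem:tails}
Let $E$ be a set of edges of a finite surface such that $\E|\nabla\phi(e)|\le K$ for all $e\in E$. Then $\E\exp(c\sum_{e\in E}X_e(\phi))\le C^{|E|}$.
\end{lem}

\subsection{Reference measures}

\begin{defn}
A Gibbs measure is \emph{$K$-regular} if it is a limit of finite surfaces that are Gibbs in cubes exhausting $\Z^d$ and satisfy $\limsup\E|\nabla\phi(e)|\le K$ for every edge $e$.
\end{defn}

A $K$-regular measure has log-concave marginals. It satisfies the conclusion of Lemma \ref{lem:tails} for every finite $E$, and $\Var(\psi(x)-\psi(y))\le C|x-y|$.

To construct examples, take the torus $(\Z/n\Z)^d$ with one prescribed vertex and offset $u_i$ on the edges in direction $i$. The gradients are translation invariant with means $u_i$. Integration by parts gives $\E\langle\nabla H(\phi),\phi\rangle=n^d-1$. With $e_i$ an edge in direction $i$, this yields
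\[
\sum_i\E\big[(V_i'(\nabla\phi(e_i))-V_i'(u_i))(\nabla\phi(e_i)-u_i)\big]\le1 .
\]
So $\E|\nabla\phi(e)|$ is bounded, locally uniformly in $u$. Let $\mu_u$ be a subsequential limit as $n\to\infty$. It is a Gibbs measure, because $\PP_r^b$ is continuous in $b$, and it is translation invariant and regular. For $\psi\sim\mu_u$ and $|u|\le K$, Borell's lemma and a union bound give
\begin{equation}\label{fluct}
\PP\Big(\osc_{Q_r}(\psi-\ell_u)>t\sqrt r\log r\Big)\le Ce^{-ct},\qquad t\ge0 .
\end{equation}
In particular $\mu_u$ has slope $u$.

Two edges are \emph{adjacent} if they lie in a common unit square. For $S\subset\Z^d$, let $\Gamma(S)$ be the set of edges with exactly one endpoint in $S$. Put
\[
s=(\log r)^2,\qquad T=r^{1/100}.
\]
A \emph{slab} is a time interval $[jT,(j+1)T]$ with $j\in\Z$. An edge is \emph{strong} if $|\nabla\psi(e)|\le L$, where $L=L(K)$ is a large constant. On strong edges $A_e\ge c$. The following lemma is also proved in Section \ref{sec:tails}.

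\begin{lem}\label{lem:good}
Let $\psi_t$ be the stationary dynamics in $Q_r$ with boundary data drawn from a $K$-regular measure. With probability $1-o(1)$, uniformly in the measure, the following hold on $[-r^2,0]$.
\begin{enumerate}
\item[(a)] At all times, for every cube $Q\subset Q_r$ of radius at least $r^{1/3}$ and every nonempty set $E$ of its edges, $\sum_{e\in E}X_e(\psi_t)\le C|E|\log(C|Q|/|E|)$.
\item[(b)] At all times, in every connected set of at least $s$ edges of $Q_r$, at least half of the edges are strong.
\item[(c)] For every slab $I$ and every nonempty $S\subset Q_{7r/8}$ of diameter at most $2s$, we have $\int_I\sum_{e\in\Gamma(S)}A_e\,dt\ge T^{-2}$.
\end{enumerate}
\end{lem}

\section{H\"older regularity of coupled surfaces}\label{sec:holder}

\subsection{Statement of result}

\begin{thm}\label{thm:holder}
There is $\alpha=\alpha(K)\in(0,1)$ with the following property. Let $\psi_t$ be as in Lemma \ref{lem:good}, and let $\phi_t$ be coupled to it with arbitrary, possibly random, boundary data. Put $M=\osc_{\partial Q_r}w$. On the event of Lemma \ref{lem:good}, at time $0$,
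\begin{equation}
\osc_{Q_\rho(x)}w\le CM(\rho/r)^\alpha\qquad\text{for all }x\in Q_{r/2}\text{ and }\max(M,\sqrt r)\le\rho\le r/4 .
\end{equation}
\end{thm}

The proof is deterministic on this event and follows De Giorgi's scheme. We write $\mathcal C_\rho=Q_\rho(x)\times[-\rho^2,0]$, with $x\in Q_{r/2}$ and $r^{1/3}\le\rho\le r/4$, and we drop $x$ from the notation. Endpoints of time intervals are rounded to multiples of $T$.

\subsection{Removal of small cuts}

A set of edges has the form $\Gamma(S)$ if and only if it meets every unit square an even number of times. This property passes to connected components. Given $S$ and a cube $Q$, call a component of $\Gamma(S)$ \emph{small} if it meets $Q$ and has fewer than $s$ edges. Since $d\ge2$, a small component equals $\Gamma(S')$ for a set $S'$ of diameter at most $2s$.

Let $S^*$ be the symmetric difference of $S$ and all these sets $S'$. Then $\Gamma(S^*)$ is $\Gamma(S)$ with the small components removed. Let $Q^+$ be the cube $Q$ with its radius increased by $2s$. Each edge of $\Gamma(S^*)$ in $Q$ lies in a component of $\Gamma(S)\cap Q^+$ with at least $s$ edges. So (b) gives
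\begin{equation}\label{clean}
|\Gamma(S^*)\cap Q|\le2\,\#\{\text{strong edges of }\Gamma(S)\cap Q^+\}.
\end{equation}

\subsection{Energy estimates}

Suppose that $w\le k+m$ on a cylinder $\mathcal C\subset\mathcal C_\rho$, where $0<m\le\rho$. Let $\lambda\ge1$. A \emph{barrier} is a function $\eta$ with values in $[k,k+m]$ that equals $k+m$ on the bottom and the sides of $\mathcal C$ and satisfies
\[
|\nabla\eta|\le g:=\lambda m/\rho,\qquad|\partial_t\eta|\le\lambda^2m/\rho^2 .
\]
Put $f=(w-\eta)_+$ and $\mathcal N=\int\sum_{e\in E(t)}(1+A_e)\,dt$. Since $f\le m$ and $g\le\lambda$, integrating \eqref{energy} gives
\begin{equation}\label{e0}
\sup_t\sum_xf^2+\int\sum_e|F_e||\nabla f|\,dt\le e^{C\lambda}(m/\rho)^2\mathcal N .
\end{equation}
For $\gamma\ge g$ we deduce that
\begin{equation}\label{e1}
\int\sum_eA_e|\nabla f|\,dt+\int\sum_{x:f(x)\ge\gamma}|\partial_tf(x)|\,dt\le e^{C\lambda}(m/\rho)\mathcal N .
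\end{equation}
For the first term, $|\nabla f|\le2g$ if $|\nabla w|<g$, and otherwise \eqref{secant} gives $A_e\le\Lambda(\rho/m)|F_e|$. For the second term, consider an edge at a vertex where $f\ge\gamma$. If $|\nabla w|<2g$, then $|F_e|\le Ce^{Cg}gA_e$. Otherwise $|\nabla f|\ge g$, so that $|F_e|\le|F_e||\nabla f|/g$. Now use $\partial_tf=-\nabla^*F-\partial_t\eta$ and \eqref{e0}.

\begin{lem}\label{lem:level}
Let $\gamma\ge g$ and $\hat f=\min((f-\gamma)_+,\gamma)$. Let $Q\subset Q_\rho$ be a cube and $J$ a union of slabs. There is a level $k'\in(\gamma,2\gamma)$ such that the sets $S_t=\{f_t>k'\}$ satisfy
\begin{align}
\int_J|\Gamma(S_t^*)\cap Q|\,dt&\le\frac C\gamma\int_J\sum_{e\subset Q^+}A_e|\nabla\hat f|\,dt,\label{l1}\\
\int_J|S_t\triangle S_t^*|\,dt&\le\frac{\rho^{1/2}}\gamma\,e^{C\lambda}(m/\rho)\mathcal N .\label{l2}
\end{align}
\end{lem}

\begin{proof}
It suffices to prove both bounds on average over $k'$. Then \eqref{l1} follows from \eqref{clean} and the coarea formula.

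For \eqref{l2}, let $t$ lie in a slab $I$ and put $\bar A_e=\int_IA_e$. Applying (c) to each small component gives
\[
|S_t\triangle S_t^*|\le Cs^dT^2\sum_{e\in\Gamma(S_t)}\bar A_e .
\]
The integral of the last sum over $k'$ is $\sum_e\bar A_e|\nabla\hat f_t|$. By (a) and \eqref{growth}, $A_e\le C\log r$. Comparing $\hat f_t$ with $\hat f$ at the other times in $I$, we find
\[
\sum_e\bar A_e|\nabla\hat f_t|\le\int_I\sum_eA_e|\nabla f|+CT\log r\int_I\sum_{x:f(x)\ge\gamma}|\partial_tf(x)| .
\]
Integrate over $t\in I$, sum over the slabs and use \eqref{e1}. The total loss is $Cs^dT^4\log r\le\rho^{1/2}$.
\end{proof}

\subsection{From small measure to a pointwise bound}

\begin{lem}\label{lem:sup}
There is $\beta>0$ with the following property. If $w\le k+m$ on $\mathcal C_\rho$, where $0<m\le\rho$, and $\{w>k\}$ has measure at most $\beta\rho^{d+2}$ in $\mathcal C_\rho$, then $w\le k+m/2$ on $\mathcal C_{\rho/2}$.
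\end{lem}

\begin{proof}
For $j\ge1$ let
\[
\rho_j=\frac\rho2\Big(1+\frac1j\Big),\qquad k_j=k+\frac m2\Big(1-\frac1j\Big),\qquad\gamma_j=\frac{k_{j+1}-k_j}2 .
\]
Let $\rho^{d+2}U_j$ be the measure of $\{w>k_j\}$ in $\mathcal C_{\rho_j}$. Take a barrier on $\mathcal C_{\rho_j}$ with $\eta\ge k_j$, $\eta=k_j$ on $\mathcal C_{\rho_{j+1}}$, and $\lambda=Cj^2$. Then $\gamma_j\ge g$ for $j\le\log\rho$.

Put $a=1/(8d)$. By (a) and Jensen's inequality in time, $\mathcal N\le C\rho^{d+2}U_j^{1-a}$. So \eqref{e0} gives
\begin{equation}\label{vol}
\mathcal V:=\sup_t|\{f_t>\gamma_j\}|\le e^{Cj^2}\rho^dU_j^{1-a}.
\end{equation}
Apply Lemma \ref{lem:level} with $Q=Q_\rho$. By the isoperimetric inequality on $\Z^d$,
\[
|S_t|\le|S_t|^{1/d}|S_t^*|^{(d-1)/d}+|S_t\triangle S_t^*|\le C\mathcal V^{1/d}|\Gamma(S_t^*)|+|S_t\triangle S_t^*| .
\]
The set $S_t$ contains $\{w>k_{j+1}\}$ within $\mathcal C_{\rho_{j+1}}$. Hence \eqref{e1}, \eqref{l1} and \eqref{l2} imply
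\[
U_{j+1}\le e^{Cj^2}U_j^{1-a}\big(U_j^{(1-a)/d}+\rho^{-1/2}\big).
\]
As long as $\rho^{-2d}\le U_j\le1$, this is at most $e^{Cj^2}U_j^{1+a}$. If $\beta$ is small, it follows that $U_j\le\exp(-(1+a)^j)$ up to the first $j$ with $U_j<\rho^{-2d}$. That $j$ is at most $C\log\log\rho$, so \eqref{vol} gives $\mathcal V<1$. Thus $w\le k_j+\gamma_j\le k+m/2$ on $\mathcal C_{\rho_{j+1}}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:holder}}

By Lemma \ref{lem:coupling}, $w$ has oscillation at most $M$ over all sites and times. By iteration, it suffices to find $\theta,\kappa_0>0$ such that
\begin{equation}\label{decay}
\osc_{\mathcal C_{\theta\rho}}w\le(1-\kappa_0)M',\qquad\text{whenever }\rho\ge\sqrt r\text{ and }M':=\osc_{\mathcal C_\rho}w\le\rho .
\end{equation}
We may assume that $M'>0$ and $0\le w\le M'$ on $\mathcal C_\rho$. Let $t_1=-c_1\rho^2$, with $c_1$ small. All our estimates hold for $-w$ as well. So we may assume that $w\le M'/2$ on at least half of $Q_\rho$ at time $t_1$.

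\emph{Step 1.} Choose a constant $\sigma>0$ such that $Q'=Q_{(1-\sigma)\rho}$ has $|Q'|\ge0.95|Q_\rho|$. Apply \eqref{energy} with a time independent $\eta\ge M'/2$ that equals $M'/2$ on $Q'$ and $M'$ on $\partial Q_\rho$. By (a), for $t\in[t_1,0]$,
\[
\sum_xf_t^2\le M'^2|Q_\rho|\big(\tfrac18+Cc_1\big).
\]
If $c_1$ is small, then at most $0.9|Q_\rho|$ sites of $Q'$ have $w>7M'/8$. Hence
\begin{equation}\label{low}
|\{w_t\le7M'/8\}\cap Q'|\ge c\rho^d,\qquad t\in[t_1,0].
\end{equation}

\emph{Step 2.} Let $n_0$ be a large constant. For $n_0\le n\le2n_0$ put $m=2^{-n}M'$ and $k=M'-m$. Let $\mathcal N_n$ be the integral over $[t_1,0]$ of the sum of $A_e$ over the edges of $Q_\rho$ that meet $\{k<w<k+3m/4\}$. These intervals of values have bounded overlap. So by (a) we can fix $n$ with $\mathcal N_n\le C\rho^{d+2}/n_0$.

Take a barrier on $\mathcal C_\rho$ that equals $k$ on $(Q')^+\times[t_1,0]$, with $\lambda\le C$. Apply Lemma \ref{lem:level} with $\gamma=m/4$, $Q=Q'$ and $J=[t_1,0]$. Put $\kappa=\sqrt{n_0}\,m/\rho$, so that $\kappa\le\min(1,m/4)$. An edge of $(Q')^+$ with $|\nabla w|<\kappa$ and $\nabla\hat f\ne0$ is counted in $\mathcal N_n$. An edge with $|\nabla w|\ge\kappa$ has $A_e\le\Lambda|F_e|/\kappa$. By \eqref{e0},
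\[
\int_J\sum_{e\subset(Q')^+}A_e|\nabla\hat f|\le\kappa\mathcal N_n+\frac C\kappa(m/\rho)^2\rho^{d+2}\le\frac{Cm\rho^{d+1}}{\sqrt{n_0}} .
\]
The Poincar\'e inequality on $Q'$, applied to the indicator of $S_t^*$, gives
\[
|S_t\cap Q'|\,|Q'\setminus S_t|\le C\rho^{d+1}|\Gamma(S_t^*)\cap Q'|+C\rho^d|S_t\triangle S_t^*| .
\]
By \eqref{low}, $|Q'\setminus S_t|\ge c\rho^d$. So by \eqref{l1} and \eqref{l2}, the set $\{w>M'-m/2\}$ has measure at most $C(n_0^{-1/2}+\rho^{-1/2})\rho^{d+2}$ in $Q'\times J$.

\emph{Step 3.} If $n_0$ is large, Lemma \ref{lem:sup} applies on the cylinder of radius $\sqrt{c_1}\rho$. It gives $w\le M'-m/4$ on the cylinder of half that radius. This proves \eqref{decay}. \qed

\section{Improvement of flatness}\label{sec:flat}

\subsection{Comparison with the reference measure}

\begin{lem}\label{lem:compare}
Let $|u|\le K$ and $r^{-1/3}\le\delta\le K$, and let $b$ be $(u,\delta)$-flat on $\partial Q_r$. Couple $\phi\sim\PP_r^b$ with $\psi\sim\mu_u$ as in Lemma \ref{lem:coupling}, and put $\eps_e=\E[F_e\nabla w(e)]$. Then
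\begin{equation}\label{c1}
\E\osc_{Q_r}(\phi-\ell_u)\le\delta r+C\sqrt r\log r,\qquad\sum_{e\subset Q_{3r/4}}\eps_e\le C\delta^2r^d .
\end{equation}
Moreover, for every edge $e$,
\begin{gather}
\|\nabla\phi(e)\|_{L^4}\le C(1+\eps_e),\qquad\PP(e\text{ is strong and }|\nabla w(e)|>1)\le C\eps_e,\label{c2}\\
V_e''(\nabla\phi(e))\le C\big(X_e(\psi)+F_e\nabla w(e)\big).\label{c3}
\end{gather}
\end{lem}

\begin{proof}
The first bound follows from Lemma \ref{lem:coupling} and \eqref{fluct}. For the second, apply \eqref{energy} with $\eta$ equal to $\min_{\partial Q_r}w$ on $Q_{3r/4}$ and to $\max_{\partial Q_r}w$ on $\partial Q_r$. Here $g\le CM/r$, where $M=\osc_{\partial Q_r}w$. By \eqref{fluct}, $\|e^{Cg}g^2\|_{L^2}\le C\delta^2$. Since $\|A_e\|_{L^2}\le C$, the bound follows by taking expectations.

By \eqref{secant}, $F_e\nabla w\ge cA_e\min(|\nabla w|^2,|\nabla w|)$. This gives the second part of \eqref{c2}. It also shows that $|\nabla\phi(e)|\le C(1+\eps_e)$ with probability at least $2/3$, and Borell's lemma gives the first part. Finally, $|F_e|\le CA_e+F_e\nabla w$, so \eqref{c3} follows from \eqref{growth}.
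\end{proof}

\subsection{Decay of the excess}

Define $\Exc_\rho(\phi)=\rho^{-1}\min_{u'\in\R^d}\osc_{\partial Q_\rho}(\phi-\ell_{u'})$.

\begin{prop}\label{prop:flat}
For every $K$ there are $\vartheta,\delta_0\in(0,1/8)$ with the following property. If $|u|\le K$, $r^{-1/3}\le\delta\le\delta_0$ and $b$ is $(u,\delta)$-flat on $\partial Q_r$, then $\E_r^b\Exc_{\vartheta r}(\phi)\le\delta/4$.
\end{prop}

\begin{proof}
Consider any sequence of such data with $\delta\to0$, so that $r\to\infty$. We show that $\limsup\delta^{-1}\E\Exc_{\vartheta r}\le C\vartheta^{\alpha'}$ for each small $\vartheta$, with $C$ and $\alpha'>0$ depending only on $K$. This suffices.

\emph{Step 1: compactness.} For $p\in[-\frac12,\frac12]^d$ let
\[
v_r(p)=\frac{\phi(rp)-\ell_u(rp)-c_r}{\delta r},
\]
where $c_r$ is the midpoint of the range of $b-\ell_u$. Let $\mathcal K$ be the set of functions bounded by $1$ whose $C^\alpha$ seminorm is at most a large constant. It is convex, and compact in the uniform norm. Lemma \ref{lem:coupling}, Theorem \ref{thm:holder} and \eqref{fluct} give $\E\dist(v_r,\mathcal K)\to0$. By convexity the same holds for the conditional mean $\bar v_r$ of $v_r$ given the values on $\partial Q_{r/2}$.

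Apply Lemma \ref{lem:var} conditionally, along the segment from a site $y$ to $\partial Q_{r/2}$ in the first coordinate direction. By \eqref{c2}, the mean distance from $\phi(y)$ to its conditional mean is at most $C\sqrt r+C\sum\eps_e$, where the sum is over that segment. By \eqref{c1}, the average of this bound over $y$ is at most $C\sqrt r+C\delta^2r=o(\delta r)$. Since $\mathcal K$ is equicontinuous, $\E\|v_r-\bar v_r\|_\infty\to0$.

We may discard a set of values of $\phi$ on $\partial Q_{r/2}$ of vanishing probability, since it contributes $o(1)$ to $\delta^{-1}\E\Exc_{\vartheta r}$. So we fix these values, and pass to a subsequence along which
\[
\E\|v_r-v\|_\infty\to0\qquad\text{for a deterministic }v\in\mathcal K .
\]
The fixed values are $(u,C\delta)$-flat. From now on $\psi$ and $\eps_e$ refer to Lemma \ref{lem:compare} applied to them on $Q_{r/2}$.

\emph{Step 2: an inequality for the increments of $v$.} Let $G=v(\cdot+z)-v$. Let $B'\subset B$ be concentric cubes of radii $\rho'<\rho$, with $B$ and $B+z$ contained in $[-\frac13,\frac13]^d$. We claim that for every $k$,
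\begin{equation}\label{dg}
\int_{B'}|\nabla(G-k)_+|^2\le\frac C{(\rho-\rho')^2}\Big(\max_B(G-k)_+\Big)^2\,|\{G\ge k\}\cap B| .
\end{equation}

Use $\phi$ and $\phi(\cdot+rz)-\ell_u(rz)$ as boundary data on the boundary of $rB$, and couple the two surfaces inside by Lemma \ref{lem:coupling}. Call them $\phi$ and $\phi'$. By the Gibbs property they have the laws of the two original fields. Hence $\tilde w=\phi'-\phi$ satisfies $\tilde w(r\,\cdot)/(\delta r)\to G$ uniformly on $B$, in probability. Let $\tilde F_e=V_e'(\nabla\phi'(e))-V_e'(\nabla\phi(e))$. We attach $\psi$ to $\phi$ with their joint law from Lemma \ref{lem:compare}.

Fix $m>\max_B(G-k)_+$. Choose $\eta\ge\delta rk$, equal to $\delta rk$ on $rB'$ and to $\delta r(k+m)$ on the boundary of $rB$, with $g\le C\delta m/(\rho-\rho')$. The event $\mathcal G$ that $\tilde w\le\eta$ on that boundary has probability $1-o(1)$. Put $\tilde f=(\tilde w-\delta rk)_+$. Then \eqref{energy}, with $\phi$ as the reference surface, gives
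\[
\E\Big[\one_{\mathcal G}\sum_{e\subset rB'}|\tilde F_e||\nabla\tilde f|\Big]\le Cg^2\,\E\sum_{e\subset rB,\ e\cap\{\tilde f>0\}\ne\emptyset}V_e''(\nabla\phi(e)).
\]
By \eqref{c1}, \eqref{c3} and the convergence of $\tilde w$, the last expectation is at most $r^d(C|\{G\ge k\}\cap B|+o(1))$. Give the point $e/r$ the mass $\delta^{-2}r^{-d}\E[\one_{\mathcal G}|\tilde F_e||\nabla\tilde f(e)|]$, and let $\mathcal M$ be a subsequential limit of these measures on $B'$. We have shown that
\begin{equation}\label{mass}
\mathcal M(B')\le Cm^2(\rho-\rho')^{-2}|\{G\ge k\}\cap B| .
\end{equation}

We next bound $\mathcal M$ from below. Fix $\kappa>0$. On a strong edge with $|\nabla\phi-\nabla\psi|\le1$ we have $V_e''(\nabla\phi)\ge c$. So \eqref{secant} gives
\[
|\nabla\tilde f|\le\kappa\delta+C(\kappa\delta)^{-1}|\tilde F_e||\nabla\tilde f| .
\]
By \eqref{c2} and H\"older's inequality, the other strong edges contribute to $\E\sum|\nabla\tilde f|$ at most
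\[
C\sum_e(1+\eps_e+\eps_{e+rz})\min(1,\eps_e)^{3/4}\le C\delta^{3/2}r^d=o(\delta r^d).
\]
Hence, for each closed cube $D$ in the interior of $B'$,
\begin{equation}\label{bv}
\limsup\frac1{\delta r^d}\,\E\Big[\one_{\mathcal G}\sum_{e\subset(rD)^+\text{ strong}}|\nabla\tilde f|\Big]\le C\kappa|D|+C\kappa^{-1}\mathcal M(D).
\end{equation}

For $t>k$ let $S=\{\tilde w>\delta rt\}$, and form $S^*$ with respect to $rD$. The two sets differ only within distance $2s$ of $\Gamma(S)$. So for almost every $t$, the rescaled sets $S^*$ converge in measure on $D$ to $\{G>t\}$, in probability. Use \eqref{clean}, lower semicontinuity of perimeter, Fatou's lemma and the coarea formula. They show that the total variation of $(G-k)_+$ in the interior of $D$ is at most a constant times the left side of \eqref{bv}. Optimizing over $\kappa$, this variation is at most $C(|D|\mathcal M(D))^{1/2}$. As $D$ is arbitrary, $(G-k)_+\in W^{1,2}(B')$, with Dirichlet integral at most $C\mathcal M(B')$. Now \eqref{mass} gives \eqref{dg}. The same proof applies to $-G$.

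\emph{Step 3: conclusion.} De Giorgi's theorem, in the form given in \cite[Chapter 2, \S6]{LU}, states the following. If $G$ and $-G$ satisfy \eqref{dg} for all $k$ and all concentric subcubes of a cube, then on any smaller concentric cube $G$ has $C^{\alpha'}$ norm at most $C\|G\|_\infty$. Here $\alpha'>0$ depends only on $d$ and the constant in \eqref{dg}.

We apply this to every increment of $v$. If $v$ is $C^{\beta'}$, then $|z|^{-\beta'}(v(\cdot+z)-v)$ is bounded in $C^{\alpha'}$ on a smaller cube, uniformly in $z$. By \cite[Lemma 5.6]{CC} this raises the H\"older exponent of $v$ by $\alpha'$, until $v$ is Lipschitz. (We decrease $\alpha'$ if necessary so that no exponent equals $1$.) One more application shows that $v$ is $C^{1,\alpha'}$ near the origin, with bounds depending only on $K$. Therefore $\limsup\delta^{-1}\E\Exc_{\vartheta r}\le C\vartheta^{\alpha'}$.
\end{proof}

\subsection{Iteration}

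\begin{prop}\label{prop:lip}
If $|u|\le K$ and $b$ is $(u,\delta)$-flat on $\partial Q_r$, then for all $1\le R\le r$,
\begin{equation}
\E_r^b\min\Big(1,\ R^{-1}\osc_{Q_R}(\phi-\ell_u)\Big)\le C(\delta+R^{-1/3}).
\end{equation}
\end{prop}

\begin{proof}
We use Proposition \ref{prop:flat} with $K+1$. Let $r_k=\vartheta^kr$, and let $k_*$ be the last index with $r_k\ge R$. Let $\mathcal F_k$ be generated by the values on and outside $\partial Q_{r_k}$. Put $u_0=u$ and $\delta_0'=\delta+r^{-1/3}$. For $k\ge1$, let $u_k$ attain the minimum in $\Exc_{r_k}$ and put $\delta_k'=\Exc_{r_k}+r_k^{-1/3}$. Let $\tau$ be the first $k$ with $\delta_k'>\delta_0$ or $|u_k-u|>1$.

On $\{\tau>k\}$, Proposition \ref{prop:flat} and \eqref{c1} give
\[
\E[\delta_{k+1}'\mid\mathcal F_k]\le\delta_k'/4+r_{k+1}^{-1/3},\qquad\E\big[|u_{k+1}-u_k|\mid\mathcal F_k\big]\le C\delta_k' .
\]
Summing, we find that
\[
Z=\sum_{k\le k_*\wedge\tau}\delta_k'+\sum_{k<k_*\wedge\tau}|u_{k+1}-u_k|\qquad\text{satisfies}\qquad\E Z\le C(\delta+R^{-1/3}).
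\]
If $\tau\le k_*$, then $Z\ge\delta_0$. If $\tau>k_*$, then by \eqref{c1} the conditional mean of $\osc_{Q_R}(\phi-\ell_u)$ given $\mathcal F_{k_*}$ is at most $CRZ$.
\end{proof}

\section{Proofs of main results}\label{sec:main}

\noindent\textbf{Proof of Theorems \ref{thm:gibbs} and \ref{thm:local}.}
Let $r\to\infty$, $\delta\to0$ and $u_r\to u$, and let $b$ be $(u_r,\delta)$-flat on $\partial Q_r$. We show that $\PP^b_r\to\mu_u$. We may assume that $\delta\ge r^{-1/3}$.

By \eqref{c1}, the data on the boundary of $Q_{r/2}(x)$ are $(u_r,o(1))$-flat with probability $1-o(1)$, for each fixed $x$. Apply Proposition \ref{prop:lip} there, with $R$ a large constant. It shows that each fixed gradient is bounded by a constant with probability at least $2/3$, for large $r$. By Borell's lemma, $\limsup\E|\nabla\phi(e)|\le C$ for every $e$. So the sequence is tight, and every limit $\nu$ is a regular Gibbs measure. By Proposition \ref{prop:lip} again, $\nu$ has slope $u$.

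We claim that $\nu$ is translation invariant. Draw $\psi$ from $\nu$, and use $\psi$ and $\psi(\cdot+\mathbf e_i)$ as boundary data on $\partial Q_n$. By Lemma \ref{lem:tails}, their difference has oscillation at most $(\log n)^2$ with probability $1-o(1)$. The two coupled surfaces have the laws of $\nu$ and of its translate. By Theorem \ref{thm:holder}, with probability $1-o(1)$ their difference has oscillation at most $Cn^{-\alpha/2}(\log n)^2$ on $Q_{\sqrt n}$. Letting $n\to\infty$ proves the claim.

Under $\nu$, the data on $\partial Q_n$ are $(u,\delta_n)$-flat on an event $\mathcal G$ of probability $1-o(1)$, for some $\delta_n\to0$. Couple $\nu$ with $\mu_u$ in $Q_n$. By \eqref{c1}, any fixed finite set of edges has a translate on which $\E[\one_{\mathcal G}\sum_eF_e\nabla w(e)]\to0$. By \eqref{secant}, $\nabla w\to0$ in probability on that translate. Both measures are translation invariant, so $\nu=\mu_u$.

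Thus $\PP^b_r\to\mu_u$. Taking $b=\ell_{u_r}$ with $r$ growing fast enough shows that $\mu_u$ is continuous in $u$. Theorem \ref{thm:local} follows by compactness. Any Gibbs measure of slope $u$ is a mixture of measures $\PP^b_r$ in which $b$ is $(u,o(1))$-flat with probability $1-o(1)$, so it equals $\mu_u$. Conditioning $\mu_u$ on a tail event of positive probability gives a Gibbs measure of slope $u$. Hence the tail is trivial. \qed

\medskip\noindent\textbf{Proof of Corollary \ref{cor:shape}.}
Let $u=\nabla h(p)$ and $\delta>0$. If $\rho$ is small, then $h-\ell_u$ has oscillation at most $\delta\rho/2$ on the cube of radius $2\rho$ around $p$. So the data on the boundary of $Q_{\rho N}(x_N)$ are $(u,\delta)$-flat with probability $1-o(1)$, and Theorem \ref{thm:local} gives the convergence.

Now let $N\to\infty$ in \eqref{c1} and in Proposition \ref{prop:flat}. We find that if $h$ is $(u',\delta')$-flat on the boundary of a cube, with $|u'-u|\le1$ and $\delta'<\delta_0$, then the same oscillation bound holds inside. Moreover $h$ is $(u'',\delta'/4)$-flat on the concentric cube that is smaller by the factor $\vartheta$, with $|u''-u'|\le C\delta'$. If $\delta$ is small, we can iterate this around every point near $p$. The slopes converge geometrically, uniformly in the point, so $h$ is $C^1$ near $p$. \qed

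\medskip\noindent\textbf{Proof of Theorem \ref{thm:whit}.}
We use a one-sided Morrey inequality. If both coordinates of $y-x$ lie in $[c\rho,\rho]$, then
\begin{equation}\label{morrey}
\phi(y)-\phi(x)\le C\Big(\rho\sum_{e\subset[x,y]}(\nabla\phi(e))_+^3\Big)^{1/3},
\end{equation}
where $[x,y]$ is the rectangle with these corners. To see this, join $x$ to $y$ by a monotone lattice path with two nearly straight pieces, meeting at a uniform point of the other diagonal of the rectangle. An edge at distance $j$ from $\{x,y\}$ is used with probability at most $C/(1+j)$. Average over the paths and apply H\"older's inequality.

\emph{Step 1.} We claim that on each compact subset of $U$, the variables $N^{-1}\max|\phi_N|$ and $N^{-2}\sum_ee^{\nabla\phi_N(e)}$ are tight.

In case (W2), \eqref{w2} shows that $\mathcal H/N^2$ is tight. This gives the second claim and an upper bound on $\phi_N(1,1)$. The logarithm of the partition function is of order $N$ \cite{Sep}, which bounds the last entry from below. The first claim follows from \eqref{morrey}, applied between a site and these two corners.

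In case (W1), suppose first that the top row is zero. By convexity and integration by parts, $\E H\le H(0)+\E\langle\nabla H(\phi),\phi\rangle\le CN^2$. Every site is joined to the top row by a straight path in direction $\mathbf e_1$ and by one in direction $-\mathbf e_2$. So $|\phi_N(x)|$ is at most the sum of $(\nabla\phi_N)_+$ along these two paths, and the average of $|\phi_N|$ over the array is of order $N$. Averaging \eqref{morrey} over one endpoint bounds the maximum on compact sets. By Lemma \ref{lem:coupling}, a general top row changes the array by at most $KN$. The second claim then follows from \eqref{c1} and \eqref{c3}, applied conditionally on the boundaries of finitely many squares.

\emph{Step 2.} We have $|\nabla\phi|=2(\nabla\phi)_+-\nabla\phi$, and the last term telescopes. So the total variation of $h_N=\phi_N(N\cdot)/N$ is locally tight. By Skorokhod's theorem we may assume, along a subsequence, that almost surely $h_N\to h$ in $L^1_{\rm loc}$ with $h\in BV_{\rm loc}(U)$. We may also assume that the measures with mass $N^{-2}(\nabla\phi_N(e))_+^3$ at $e/N$ converge to a locally finite measure $\pi$.

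For almost every $p$, the following hold almost surely, by Fubini's theorem and \cite[Section 6.1]{EG}. On the square of radius $2\rho$ around $p$, the mean distance from $h$ to an affine function of slope $\nabla h(p)$ is $o(\rho)$, and the mass of $\pi$ is $O(\rho^2)$.

Let $x\in Q_{\rho N}(Np)$ and let $\eps>0$ be small. Average \eqref{morrey} over the points $y$ for which both coordinates of $y-x$ lie in $[\eps\rho N/2,\eps\rho N]$, and do the same with $x$ and $y$ exchanged. As $N\to\infty$, this bounds the distance from $h_N(x/N)$ to the affine function by $\eps^{-2}o(\rho)+O(\eps^{1/3}\rho)$. Hence
\begin{equation}\label{wflat}
\lim_{\rho\to0}\limsup_{N\to\infty}\frac1{\rho N}\osc_{Q_{\rho N}(Np)}(\phi_N-\ell_{\nabla h(p)})=0\qquad\text{almost surely.}
\end{equation}

\emph{Step 3.} Fix such a $p$. Choose $K_1$ with $\PP(|\nabla h(p)|\le K_1)\ge0.99$, and then choose $\rho$ small. By \eqref{wflat} and Proposition \ref{prop:lip}, each gradient in $Q_{\rho N/2}(Np)$ is bounded by a constant with probability at least $2/3$, for large $N$. The array has a log-concave law, so Borell's lemma bounds the second moments of these gradients.

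By Lemma \ref{lem:var} and Borell's lemma, $\phi_N-\phi_N(Np)$ is then uniformly within $o(N)$ of its mean on this square, with probability $1-o(1)$. The mean is Lipschitz. So along a further subsequence, $(\phi_N(N\cdot)-\phi_N(Np))/N$ converges near $p$ to a deterministic Lipschitz function. Countably many such neighborhoods cover almost all of $U$, and we take a diagonal subsequence. Corollary \ref{cor:shape} and Rademacher's theorem complete the proof. \qed

\section{Proofs of the a priori estimates}\label{sec:tails}

\subsection{Proof of Lemma \ref{lem:tails}}

We may assume that $K\ge1$. Let $J_e=\E V_e'(\nabla\phi(e))$. We first show that for $e\in E$,
\begin{equation}\label{current}
|J_e|\le C,\qquad V_e'(-L_0)+c_0\le J_e\le V_e'(L_0)-c_0,
\end{equation}
for constants $L_0,c_0>0$. This is clear if $\nabla\phi(e)$ is deterministic. Otherwise, by Pr\'ekopa's theorem, its density $q$ is $e^{-V_e}$ times a log-concave function. Markov's inequality gives points $t_1\in[-2K,2K]$ and $t_0\in[4K,8K]$ with $q(t_1)\ge1/(8K)$ and $q(t_0)\le1/(16K)$. So $q$ is decreasing at $t_0$, and
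\[
-q'(t)\ge\big(V_e'(t)-V_e'(t_0)\big)q(t)\qquad\text{for almost every }t>t_0 .
\]
Integrating this, and arguing in the same way on the left, we get $\E|V_e'(\nabla\phi(e))|\le C$. If $V_e'$ is unbounded above, this gives the upper bound in \eqref{current}. If it is bounded above, use instead that $\PP(\nabla\phi(e)\le2K)\ge1/2$ and that $V_e'$ is strictly increasing. The lower bound is symmetric.

For $y\in\R^E$, let $Z(y)$ be the partition function with $V_e(\nabla\phi(e))$ replaced by $V_e(\nabla\phi(e)+y_e)$ for $e\in E$. By Pr\'ekopa's theorem, $\Phi(y)=\log(Z(y)/Z(0))$ is concave. By Jensen's inequality, $\Phi(y)\ge-y\cdot J+O(|y|^2)$ near $0$. Concavity gives $\Phi(y)\le-\Phi(-\eps y)/\eps$, and letting $\eps\to0$ yields $\Phi(y)\le-y\cdot J$ for every $y$. That is,
\begin{equation}\label{prek}
\E\exp\Big(\sum_{e\in E}\big[V_e(\nabla\phi(e))-V_e(\nabla\phi(e)+y_e)+y_eJ_e\big]\Big)\le1 .
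\end{equation}

Fix signs $\sigma_e$ and integers $n_e\ge0$. On the event that each $\nabla\phi(e)$ has sign $\sigma_e$ and $\lfloor(|\nabla\phi(e)|-L_0)_+\rfloor=n_e$, take $y_e=-\sigma_en_e$. By \eqref{current} the exponent in \eqref{prek} is at least $c_0\sum n_e$. So this event has probability at most $e^{-c_0\sum n_e}$. Summing over the signs and the $n_e$ gives
\[
\E\exp\Big(\frac{c_0}2\sum_{e\in E}|\nabla\phi(e)|\Big)\le C^{|E|}.
\]
Next fix only the signs and take $y_e=-\sigma_e$. By \eqref{growth} and \eqref{current}, the exponent is at least $c\sum|V_e'(\nabla\phi(e))|-C|E|$. Summing over the signs gives the same bound for $\sum|V'_e(\nabla\phi(e))|$. The Cauchy--Schwarz inequality completes the proof. \qed

\subsection{Proof of Lemma \ref{lem:good}}

At each fixed time the gradients of $\psi_t$ have the given regular law. So
\begin{equation}\label{ld}
\PP\Big(\sum_{e\in E}X_e(\psi_t)>y\Big)\le C^{|E|}e^{-cy}
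\end{equation}
for every set $E$ of edges. A cube $Q$ has at most $(C|Q|/n)^n$ sets of $n$ edges, and $Q_r$ has at most $r^dC^n$ connected sets of $n$ edges. By \eqref{ld} and a union bound, (a) and (b) hold at all multiples of $\tau=(\log r)^{-4}$, with probability $1-o(1)$, if the constants are large. We may require (b) with $L-1$ in place of $L$.

In particular $X_e\le C\log r$ at these times. With probability $1-o(1)$, every Brownian motion has oscillation at most $1/\log r$ on every interval of the grid. By \eqref{growth}, the drifts in \eqref{langevin} stay below $C\log r$ as long as no gradient has moved by more than $1$. Hence every height and every gradient moves by $o(1)$ between grid times. This extends (a) and (b) to all times.

For (c), we first show that the heights move more slowly than a Brownian motion. Let $x\in Q_{7r/8}$, put $R=T^{2/3}$, and let $\bar\psi(x)$ be the average of $\psi$ over $Q_R(x)$. The variable $\psi(x)-\bar\psi(x)$ is log-concave with variance at most $CR$. With probability $1-o(1)$ it stays within $\sqrt R(\log r)^2$ of its mean, for all $x$ and at all grid times. The drift of $\bar\psi(x)$ is a sum over the boundary of $Q_R(x)$, so it is at most $CR^{-1}\log r$. The martingale part has variance at most $CTR^{-d}\le C$ over a slab. Therefore, with probability $1-o(1)$,
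\begin{equation}\label{slow}
\osc_{t\in I}\psi_t(x)\le T^{1/3}(\log r)^3\qquad\text{for all slabs }I\text{ and all }x\in Q_{7r/8}.
\end{equation}

Suppose that (c) fails for some $S$ and $I$, and let $e\in\Gamma(S)$. By \eqref{ass} and the modulus of continuity above, $A_e\le CT^{-2}/\tau$ throughout $I$. During $I$ the gradient $\nabla\psi_t(e)$ ranges over an interval of length at most $C\log r$. So $V_e'(\nabla\psi_t(e))$ varies by at most $T^{-2}(\log r)^6$.

The drift of $\sum_{x\in S}\psi_t(x)$ is a signed sum of these quantities over $\Gamma(S)$. Its time integral is therefore within $1$ of an affine function on $I$. By \eqref{slow}, the Brownian motion $\sum_{x\in S}B_t(x)$ stays within $T^{2/5}$ of an affine function on $I$.

Its second differences with step $T^{9/10}$, taken over disjoint intervals, are independent Gaussians with variance at least $T^{9/10}$. There are at least $T^{1/10}/3$ of them, and each must be at most $4T^{2/5}=o(T^{9/20})$ in absolute value. This has probability at most $2^{-T^{1/10}/3}$. There are at most $r^C2^{Cs^d}$ pairs $(S,I)$, so a union bound proves (c). \qed

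\end{document}
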